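# Uniqueness and non-uniqueness for the vacant set of random interlacements on transitive graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every transient transitive graph, the vacant set of random interlacements has 0, 1 or infinitely many infinite clusters. On unimodular transitive graphs we show that these three phases occur in monotone order, simultaneously for all levels. In particular, simultaneous uniqueness holds on every transient amenable transitive graph. On unimodular graphs we also prove that infinite clusters are indistinguishable and that uniqueness is equivalent to long-range order. If the graph is moreover nonamenable, there is no percolation at criticality. The main tool is a substitute for finite energy that does not depend on the geometry of the graph.

## 1. Introduction

Let $G=(V,E)$ be a connected, locally finite, transient, vertex-transitive graph, and fix $o\in V$. Let $(\mathcal V^u)_{u\ge0}$ be the vacant sets of random interlacements on $G$, in their standard decreasing coupling [13, 15]. Let $N(u)$ be the number of infinite clusters of $\mathcal V^u$, and let $D^u$ be their union. Put
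$$\theta(u)=\mathbb P(o\in D^u),\qquad u_*=\inf\{u:\theta(u)=0\}\in[0,\infty].$$

### Previous results

- Teixeira [14] proved that on $\mathbb Z^d$, $N(u)\le1$ almost surely for each fixed $u$. In Remark 3.5 of that paper he asked on which graphs $N(u)\in\{0,1,\infty\}$, and whether uniqueness holds for all $u$ simultaneously.
- Mu and Sapozhnikov [11] proved that $N(u)\le1$ almost surely, for each fixed $u$, whenever $G$ is amenable. Their proof uses connectedness of the interlacement set. This fails at small $u$ on every nonamenable $G$ [16].
- On $\mathbb Z^d$, Goswami, Rodriguez and Shulzhenko [5] proved a quantitative local uniqueness statement that holds at once for all levels in $[0,u]$, for any $u<u_*$. Together with [14], this gives simultaneous uniqueness on $\mathbb Z^d$.

On trees the vacant cluster is a branching process [15]. I know of no earlier general result on the number of infinite vacant clusters on nonamenable graphs, or on simultaneous uniqueness on amenable graphs.

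### New results

**Theorem 1.** For every $G$ as above and every $u\ge 0$, $N(u)$ is almost surely equal to a constant in $\{0,1,\infty\}$.

The graph $G$ is *unimodular* if some transitive group $\Gamma$ of automorphisms satisfies the mass-transport principle: $\sum_y m(o,y)=\sum_y m(y,o)$ for every diagonally $\Gamma$-invariant $m\ge0$. All Cayley graphs and all amenable transitive graphs are unimodular [9, Chapter 8]. Below, "invariant" refers to such a $\Gamma$, or to $\operatorname{Aut}(G)$ when unimodularity is not assumed.

**Theorem 2.** Let $G$ be unimodular. There is a constant $u_1\in[0,u_*]$ such that the following hold on a single event of probability one.

(a) $N(u)=1$ for all $u<u_1$, $\;N(u)=\infty$ for all $u\in(u_1,u_*)$, and $N(u)=0$ for all $u>u_*$.

(b) For all $0\le u<v<u_*$, every infinite cluster of $\mathcal V^u$ contains an infinite cluster of $\mathcal V^v$.

(c) If $G$ is amenable, then $N(u)\le1$ for all $u\ge0$.

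(d) If $G$ is nonamenable, then $N(u)=0$ for all $u\ge u_*$.

Moreover, $\theta$ is continuous on $[0,u_*)$, and on all of $[0,\infty)$ if $G$ is nonamenable.

**Theorem 3.** Let $G$ be unimodular and fix $u>0$.

(a) The following are equivalent:

1. $N(u)=1$ almost surely;
2. $\inf_x\mathbb P(o\leftrightarrow x\text{ in }\mathcal V^u)>0$;
3. with positive probability, an independent simple random walk visits some cluster of $\mathcal V^u$ infinitely often.

(b) Let $\mathcal A$ be an invariant Borel set of pairs of subsets of $V$. Almost surely, $(C,\mathcal V^u)\in\mathcal A$ holds either for all infinite clusters $C$ of $\mathcal V^u$ or for none.

Theorem 1 answers Teixeira's first question for all transient transitive graphs. Theorem 2(c) answers the second for all amenable ones; on $\mathbb Z^d$ it is only a short new proof of a consequence of [5, 14]. We do not extend Theorems 2 and 3 to nonunimodular graphs, and we do not decide whether $\theta(u_*)=0$ on amenable graphs.

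### Method and credit

The proofs in [11, 14] join two clusters by rerouting finite pieces of trajectories. In general this is impossible: on a tree, a trajectory must cross every vertex that separates its two limit ends. The new step here is Proposition 3.1. We double a long piece of each obstructing trajectory, give the copy two fresh tails, and then pair the four tails differently.

The remaining arguments build on ideas from Bernoulli percolation:

- the merging argument of Newman and Schulman [12];
- the counting argument of Burton and Keane [3], and the idea of Hutchcroft and Pan [7] of running it along a random walk;
- the use of mass transport by Häggström and Peres [6];
- the criticality argument of Benjamini, Lyons, Peres and Schramm [2];
- the random-walk approach to indistinguishability of Lyons and Schramm [10].

The rerouting in Section 5 is inspired by [11], but goes through a vacant cluster. Monotonicity and forgetting how tails are paired also appear together in Collin's 0–1 law [4].

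## 2. Preliminaries

A *trajectory* is a doubly infinite nearest-neighbour path that visits each vertex finitely often, taken modulo time shift. Let $\nu$ be the interlacement measure [15]. Let $\omega$ be a Poisson process of pairs (trajectory, label) with intensity $\nu\otimes dt$, where $t>0$. Let $\omega^u$ be the unlabelled process of trajectories with label at most $u$. We write $\mathcal V(\cdot)$ for the set of vertices not visited by a collection of trajectories, so $\mathcal V^u=\mathcal V(\omega^u)$.

Only finitely many trajectories of $\omega^u$ meet a given finite set. Hence
$$\mathcal V^u=\bigcup_{v>u}\mathcal V^v\quad\text{for all }u.\tag{2.1}$$

Let $W^z$ denote a two-sided simple random walk with $W^z(0)=z$. For measurable $f\ge0$,
$$\int\sum_{n:\,w(n)=z}f\big(w(n+\cdot)\big)\,\nu(dw)=\mathbb E f(W^z).\tag{2.2}$$
To see this, let $\kappa$ be the probability that the walk never returns to its start. By definition, the restriction of $\nu$ to trajectories visiting $z$ is $\kappa$ times the law of a walk from $z$, preceded by the reversal of an independent walk conditioned not to return to $z$. So both sides of (2.2) give mass $\kappa^2(1-\kappa)^{i+j}$ to paths with $i$ visits to $z$ before time $0$ and $j$ visits after. The conditional laws of the pieces agree by reversibility.

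Cauchy–Schwarz and transitivity give $p_n(z,y)\le p_{2\lfloor n/2\rfloor}(o,o)$ for the transition probabilities. By transience, for finite $K$,
$$\mathbb P(W^z\text{ meets }K)\to0\quad\text{as }d(o,z)\to\infty.\tag{2.3}$$
By (2.2) and (2.3), the $\nu$-measure of the trajectories meeting both $K$ and a distant translate of $K$ tends to $0$. So $\omega$ is mixing, hence ergodic. In particular each $N(u)$ is almost surely constant.

We use the following consequence of the multivariate Mecke formula [8, Chapter 4], for a Poisson process $\Pi$ of intensity $\lambda$.

> **(M)** A measurable property of $(\Pi;p_1,\dots,p_k)$ holds $\mathbb P\otimes\lambda^{\otimes k}$-almost everywhere if and only if, almost surely, it holds for $(\Pi-\sum_ip_i;\,p_1,\dots,p_k)$ for all distinct points $p_1,\dots,p_k$ of $\Pi$.

To *reroute* a trajectory is to replace a finite segment by a finite path with the same endpoints, keeping the label.

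**Lemma 2.1.**

(a) Let $u>0$. Let $w_1,\dots,w_k$ be independent of each other and of $\omega^u$, with laws absolutely continuous with respect to $\nu$. Then the law of $\omega^u+\sum_iw_i$ is absolutely continuous with respect to that of $\omega^u$.

(b) Let $\Omega_0$ be an almost sure event. Almost surely, every configuration obtained from $\omega$ by deleting or rerouting finitely many trajectories lies in $\Omega_0$.

*Proof.* Part (a) and the statement on deletion are instances of (M).

Condition $W^z$ to follow a given finite path from time $0$. Its two remaining tails are then independent walks from the endpoints of that path, whatever the path is. There are countably many finite paths. So by (2.2), the trajectories that can be rerouted into a given $\nu$-null set form a $\nu$-null set.

For almost every $(\omega,t)$, the set $\{w:\omega+(w,t)\notin\Omega_0\}$ is $\nu$-null. Hence by (M), almost surely every rerouting of one trajectory of $\omega$ gives a configuration in $\Omega_0$. This is again an almost sure event, so we can iterate. ∎

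**Lemma 2.2.** Fix $u>0$, $m\ge1$ and an event $A$ for $\omega^u$. Let $W^{z_1},\dots,W^{z_m}$ be independent of each other and of $\omega^u$. As $\min_jd(o,z_j)\to\infty$,
$$\mathbb P\Big(\mathbf 1_A\big(\omega^u+\textstyle\sum_jW^{z_j}\big)\ne\mathbf 1_A(\omega^u)\Big)\to0 .$$

*Proof.* Let $\ell_z$ be the total number of visits of $\omega^u$ to $z$. It is a Poisson sum of geometric variables, and its law does not depend on $z$. For $0\le f\le1$, the Mecke formula, (2.2) and Cauchy–Schwarz give
$$\mathbb Ef(\omega^u+W^z)=u^{-1}\mathbb E[\ell_zf(\omega^u)]\le c\,(\mathbb Ef(\omega^u))^{1/2},$$
with $c\ge1$ independent of $z$. Iterating, for any event $E$,
$$\mathbb P\big(\omega^u+\textstyle\sum_jW^{z_j}\in E\big)\le c^2\,\mathbb P(\omega^u\in E)^{2^{-m}}.$$

Given $\varepsilon>0$, choose an event $A'$ determined by the trajectories meeting a finite set $K$, with $\mathbb P(A\triangle A')<\varepsilon$. The probability in the lemma is at most
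$$\varepsilon+c^2\varepsilon^{2^{-m}}+\sum_j\mathbb P(W^{z_j}\text{ meets }K).$$
Now use (2.3). ∎

We also record a simple fact.

> **(H)** A bounded random function on $V$ that has invariant law and is subharmonic or superharmonic is almost surely harmonic.

Indeed, its Laplacian at each vertex has a fixed sign and mean zero.

## 3. Gluing, and the proof of Theorem 1

**Proposition 3.1 (gluing).** Fix $u>0$ and a finite set $K\subset V$. Let $A^+$, $A^-$, $\Omega_0$ be Borel families of subsets of $V$, with $A^+$ increasing and $A^-$ decreasing. Suppose that
$$\mathbb P(\mathcal V^u\in A^+\cap A^-)>0,\qquad\mathbb P(\mathcal V^u\in\Omega_0)=1.$$
Then there exist $\eta\in A^+\cap A^-\cap\Omega_0$ and $\eta'\in\Omega_0$ such that $\eta\cup K\subset\eta'$ and $\eta'\setminus\eta$ is finite.

The three families may also depend measurably on a random variable $\xi$ independent of $\omega^u$. By Fubini's theorem the hypotheses, and hence the conclusion, then hold for some value of $\xi$.

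*Proof.* Choose $k$ such that, with positive probability, $\mathcal V^u\in A^+\cap A^-$ and exactly $k$ trajectories of $\omega^u$ meet $K$. If $k=0$, take $\eta=\eta'$. Otherwise (M) and (2.2) provide $z_1,\dots,z_k\in K$ such that the event
$$H=\Big\{K\subset\mathcal V(\omega^u),\ \ \mathcal V\big(\omega^u+\textstyle\sum_iW_i\big)\in A^+\cap A^-\Big\}$$
has positive probability. Here $W_i$ is a two-sided walk from $z_i$, and these walks are independent of each other and of $\omega^u$.

Fix $n\ge1$. Given $\omega^u$ and the $W_i$, let $Y_i^\pm$ be $2k$ independent two-sided walks started at the points $W_i(\pm n)$. Define paths $\widetilde W_i$ and $U_i^\pm$ as follows, where $j\ge0$:
$$\widetilde W_i=W_i\text{ on }[-n,n],\qquad \widetilde W_i(\pm(n+j))=Y_i^\pm(j),$$
$$U_i^\pm(j)=Y_i^\pm(j),\qquad U_i^\pm(-j)=W_i(\pm(n+j)).$$
Put
$$\eta=\mathcal V\Big(\omega^u+\sum_i(W_i+\widetilde W_i)\Big),\qquad\eta'=\mathcal V\Big(\omega^u+\sum_i(U_i^++U_i^-)\Big).$$
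The two configurations use the same tails, so $\eta=\eta'\setminus\bigcup_iW_i[-n,n]$. Thus $\eta\subset\eta'$, and the difference is finite.

*Both sets lie in $\Omega_0$ almost surely.* Condition on the segments $W_i|_{[-n,n]}$. The $U_i^\pm$ are then independent two-sided walks. The paths $W_i,\widetilde W_i$ are also independent, and each is a two-sided walk conditioned on an event of positive probability. So Lemma 2.1(a) applies to both configurations.

*The other requirements hold on most of $H$.* On $H$ we have $\eta\in A^-$, because $A^-$ is decreasing. Also
$$\eta\supset\mathcal V\Big(\omega^u+\sum_iW_i+\sum_i(Y_i^++Y_i^-)\Big).$$
Condition on the whole paths $W_i$, and apply Lemma 2.2 to the event $\{\mathcal V(\omega^u+\sum_iW_i)\in A^+\}$ and the walks $Y_i^\pm$. Their starting points tend to infinity with $n$, and $A^+$ is increasing. By dominated convergence, $\mathbb P(H,\ \eta\notin A^+)\to0$.

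Finally, on $H$ we have $K\subset\eta'$ unless some $U_i^\pm$ meets $K$. By (2.3) the probability of this tends to $0$. So for large $n$ all the requirements hold together with positive probability. ∎

**Proof of Theorem 1.** Clearly $N(0)=1$. Suppose $N(u)=k$ almost surely, with $2\le k<\infty$. Choose $x_1,\dots,x_k$ that lie in distinct infinite clusters with positive probability, and a finite connected set $K$ containing them. Apply Proposition 3.1 with:

- $A^+$: every $x_i$ is in an infinite cluster;
- $A^-$: no two of the $x_i$ are connected;
- $\Omega_0$: there are exactly $k$ infinite clusters.

Every infinite cluster of $\eta$ meets $K$. Since $\eta'\setminus\eta$ is finite, every infinite cluster of $\eta'$ contains an infinite cluster of $\eta$. As $K\subset\eta'$, the set $\eta'$ has only one infinite cluster. This contradicts $\eta'\in\Omega_0$. ∎

Gluing three infinite clusters in the same way gives the following. (If it failed, we could take $\Omega_0$ to be the event that no such cluster exists.)

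**Corollary 3.2.** If $N(u)=\infty$ almost surely, then with positive probability there are a cluster $C$ of $\mathcal V^u$ and a finite set $F$ such that $C\setminus F$ has at least three infinite components.

## 4. Stability at fixed levels

From now on $G$ is unimodular. We often use this consequence of the mass-transport principle: in an invariant transport where the expected mass sent by a vertex is finite, almost surely no vertex receives infinite mass.

A *branch* of a cluster $C$ is an infinite component of $C\setminus F$, for some finite $F$. Equivalently, it is an infinite connected set $Q\subset C$ with finitely many neighbours in $C\setminus Q$. By local finiteness, a branch with finitely many vertices removed still contains a branch.

**Lemma 4.1.** Fix $u$, and let $D$ be a random set such that $(\mathcal V^u,D)$ has invariant law. Almost surely, if a cluster of $\mathcal V^u$ meets $D$, then all its branches meet $D$.

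*Proof.* Let each vertex of such a cluster $C$ divide unit mass equally among the points of $C\cap D$ nearest to it in the graph metric of $C$. Suppose an infinite component $Q$ of $C\setminus F$ misses $D$, where $F\subset C$ is finite. A shortest path from $y\in Q$ to $D$ passes through some $x\in F$, and ends at a point of $D$ nearest to $x$. So all the mass of $Q$ goes to a finite set, and some vertex receives infinite mass. ∎

The next lemma holds for all lower levels at once.

**Lemma 4.2.** Fix $v$. Almost surely, for all $u<v$: if a cluster $C$ of $\mathcal V^u$ meets $D^v$, then every branch of $C$ contains an infinite connected subset of $\mathcal V^v$.

*Proof.* Suppose a branch $Q$ violates this, and let $F$ be its finite set of neighbours in $C\setminus Q$. Every component of $Q\cap D^v$ is finite, and is therefore adjacent to $F$. So $Q\cap D^v$ is finite. Shrinking $Q$ and updating $F$, we may assume $Q\cap D^v=\emptyset$.

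By (2.1) there is a rational $s\in(u,v)$ such that every vertex of $F$ is joined to $D^v$ in $\mathcal V^s$. Let $D$ be the union of the clusters of $\mathcal V^s$ that meet $D^v$. Then $F\subset D\subset\mathcal V^u$.

Every component of $Q\cap D$ is adjacent to $F$, so there are finitely many of them. None is infinite, by Lemma 4.1 at level $s$, since it would be a branch missing $D^v$. Hence $Q\cap D$ is finite. An infinite component $Q'$ of $Q\setminus D$ is then an infinite cluster of $\mathcal V^u\setminus D$ whose set $Z$ of neighbours in $D$ is finite and nonempty.

We show that, for each fixed $s$, almost surely no such cluster exists at any level $u$. For rational $t$ and $y\in\mathcal V^t\setminus D$, let $Z_t(y)$ be the set of vertices of $D$ adjacent to the cluster of $y$ in $\mathcal V^t\setminus D$. These sets decrease with $t$. If one of them is finite and nonempty, let $y$ divide unit mass equally among the points of the smallest nonempty one. This transport does not depend on $u$.

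For $y\in Q'$ and rational $t>u$ close enough to $u$, (2.1) gives $\emptyset\ne Z_t(y)\subset Z$. So the finite set $Z$ receives infinite mass, which has probability zero. ∎

**Proposition 4.3.** Fix $0\le u<v$ with $\theta(v)>0$. Almost surely every infinite cluster of $\mathcal V^u$ meets $D^v$.

*Proof.* By ergodicity $D^v\neq\emptyset$ almost surely, so we may assume $u>0$. Write $\mathcal V^v=\mathcal V^u\cap\xi$, where $\xi$ is the vacant set of the trajectories with labels in $(u,v]$. The set $\xi$ is independent of $\omega^u$.

If the claim fails, there are $x,z\in V$ such that $\mathcal V^u\in A^+\cap A^-$ with positive probability, where:

- $A^+$: $x$ is in an infinite cluster of $\eta$, and $z$ is in an infinite cluster of $\eta\cap\xi$;
- $A^-$: the cluster of $x$ in $\eta$ contains no infinite connected subset of $\xi$.

Let $\Omega_0$ be the conclusion of Lemma 4.2 for the pair $(\eta,\eta\cap\xi)$ in place of $(\mathcal V^u,\mathcal V^v)$. Apply Proposition 3.1 with $K$ a path from $x$ to $z$.

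The cluster of $x$ in $\eta'$ contains an infinite cluster of $\eta'\cap\xi$. The cluster of $x$ in $\eta$ is a branch of it that contains no infinite connected subset of $\xi$. This contradicts $\eta'\in\Omega_0$. ∎

Thus uniqueness at a level implies uniqueness at each lower level. Define
$$u_1=\sup\{u\ge0:N(u)=1\text{ a.s.}\}.$$
With Theorem 1 we obtain, for each fixed $u$,
$$N(u)=1\text{ a.s. if }u<u_1,\qquad N(u)=\infty\text{ a.s. if }u_1<u<u_*.\tag{4.1}$$

## 5. Simultaneous uniqueness

**Lemma 5.1.** Let $v>0$ and suppose $N(v)=1$ almost surely. Then almost surely:

(a) for every finite $K$, the set $D^v\setminus K$ has exactly one infinite component;

(b) every trajectory of $\omega^v$ is adjacent to $D^v$ at a set of times that is unbounded in both directions.

*Proof.* (a) Suppose $D^v\setminus K$ has two infinite components. Enlarge $K$ to a finite connected set met by a trajectory of $\omega^v$. Insert into that trajectory a loop with range $K$. The new vacant set $\mathcal V^v\setminus K$ has at least two infinite clusters, contrary to Lemma 2.1(b).

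(b) Given $\omega$, the probability that a walk from $x$ hits $D^v$ is superharmonic in $x$. By (H) it is harmonic. It equals $1$ on $D^v$, so it equals $1$ everywhere.

Hence an independent walk $W^z$ hits $D^v$. By Lemma 2.1(a), the set $\mathcal V(\omega^v+W^z)$ has a unique infinite cluster $D'$. It is a proper subset of the connected set $D^v$, so it has a neighbour in $D^v\setminus D'$. That neighbour must lie on $W^z$. By (M) and (2.2), every trajectory of $\omega^v$ is therefore adjacent to $D^v$ at some time.

For each trajectory that has a last such time, send unit mass, for each of its time steps, from its current position to its position at that last time. A vertex sends expected mass at most $\mathbb E\ell_o=v$, while each target receives infinite mass. So no trajectory has a last such time. In the same way, none has a first. ∎

**Proposition 5.2.** Almost surely, $N(u)=1$ for all $u<u_1$.

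*Proof.* Fix a rational $v\in(0,u_1)$. By (4.1), almost surely $N(s)=1$ for all rational $s\le v$. Call a level $u<v$ *exceptional* if $\mathcal V^u$ has an infinite cluster $C$ disjoint from $D^v$. We must show that there are no exceptional levels.

Such a cluster satisfies
$$C\text{ contains no infinite connected subset of }\mathcal V^t,\text{ for any }t>u.\tag{5.1}$$
Otherwise $C$ would contain $D^s\supset D^v$ for a rational $s$ slightly above $u$.

It follows that $u=\sup\{t:x\in D^t\}$ for every $x\in C$. So the exceptional levels form a countable, measurably enumerated set, which is unchanged by automorphisms. If this set had exactly one element with positive probability, ergodicity would make that element deterministic, contrary to (4.1). It remains to exclude two exceptional levels.

Suppose $u'<u''$ are exceptional, with corresponding clusters $C'$ and $C''$. Pick a rational $s\in(u',u'')$ and a finite connected set $K$ meeting both clusters. Let $D_K$ be the infinite component of $D^v\setminus K$. Then $D^v\setminus D_K$ is finite.

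Consider a trajectory $w$ of $\omega^s$ that meets $K$. By Lemma 5.1 there are times $a<b$ such that $w(a)$ and $w(b)$ are adjacent to $D_K$, and $w$ visits $K$ only during $(a,b)$. Reroute $w$ between these times through $D_K$. Do this for each of the finitely many such trajectories, and call the resulting vacant sets $\widehat{\mathcal V}^t$.

Now $K\subset\widehat{\mathcal V}^s$. The inserted vertices lie in $D^v$, which misses $C'\cup C''$. Hence $C'\subset\widehat{\mathcal V}^{u'}$ and $C''\subset\widehat{\mathcal V}^s$. So $C'\cup K\cup C''$ lies in one cluster of $\widehat{\mathcal V}^{u'}$, and that cluster contains an infinite cluster of $\widehat{\mathcal V}^s$.

Only finitely many vertices have changed status. Therefore $C'$ is a branch of this cluster, and by (5.1) it contains no infinite connected subset of $\widehat{\mathcal V}^s$. The rerouted configuration thus violates Lemma 4.2 with upper level $s$. By Lemma 2.1(b), this has probability zero. ∎

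**Proof of Theorem 2(a) and (c).** Proposition 5.2 covers $u<u_1$. For $u\in(u_1,u_*)$, choose rationals $s,t$ with $u_1<s<u<t<u_*$. By (4.1) and Proposition 4.3, $\mathcal V^s$ has infinitely many infinite clusters, and each meets $D^t\subset D^u$. So $N(u)=\infty$. For $u>u_*$, compare with a rational level in $(u_*,u)$. This proves (a).

If $G$ is amenable, then $N(u)\le1$ almost surely for each fixed $u$, by [11]. Hence $u_1=u_*$. Part (c) follows from (a), together with [11] at the single level $u_*$ if it is finite. ∎

## 6. A counting lemma and the critical level

**Lemma 6.1.** Let $F,F'$ be disjoint nonempty connected subsets of a connected graph $C$. Let $Q$ and $Q'$ be components of $C\setminus F$ and $C\setminus F'$ respectively, with $Q\cup Q'\ne C$.

(a) If $F'\subset Q$, then $Q'\subset Q$.

(b) If $Q\cap Q'\ne\emptyset$, then $F'\subset Q$ or $F\subset Q'$.

*Proof.* (a) The set $C\setminus Q$ is connected and avoids $F'$. So it is either contained in $Q'$ or disjoint from $Q'$. The first case would give $Q\cup Q'=C$.

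(b) If neither inclusion holds, then $F'\cap Q=F\cap Q'=\emptyset$, since $F$ and $F'$ are connected. Each of $Q,Q'$ is then contained in the other. But $Q$ has a neighbour in $F$, whereas all outside neighbours of $Q'$ lie in $F'$. ∎

**Lemma 6.2.** Let $\mu$ be a finite measure on the vertices of a connected graph $C$, and let $F_1,\dots,F_m$ be disjoint nonempty connected subsets. Suppose each $C\setminus F_i$ has three components of mass at least $M>0$. Then $m\le\mu(C)/M$.

*Proof.* Fix $\rho\in C$. For each $i$ choose two components $Q_i^1,Q_i^2$ of $C\setminus F_i$ that avoid $\rho$ and have mass at least $M$. By Lemma 6.1, any two of these $2m$ sets are nested or disjoint. Also, for $i\ne j$, we have $Q_j^a\subset Q_i^b$ if and only if $F_j\subset Q_i^b$.

So the sets are distinct, and $Q_j^1,Q_j^2$ have the same strict supersets among them. In the forest given by inclusion, every non-leaf therefore has at least two children. Hence there are at least $m$ leaves, and the leaves are disjoint sets. ∎

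Let $B_r(x)$ be the ball of radius $r$ in $G$. When the level $u$ is fixed and $x\in\mathcal V^u$, write $C(x)$ for the cluster of $x$, and $F_r(x)$ for the component of $x$ in $\mathcal V^u\cap B_r(x)$. The finite connected sets $F_r(x)$ increase to $C(x)$.

**Proof of Theorem 2(d).** We follow the scheme of [2]. Suppose $G$ is nonamenable, $u=u_*<\infty$ and $\theta(u)>0$. For $v>u$ all clusters of $\mathcal V^v$ are finite, and $\mathcal V^v\uparrow\mathcal V^u$ as $v\downarrow u$. By Theorem 1 there are two cases.

*Case $N(u)=1$.* For each $y\in V$, choose $\pi(y)$ independently and uniformly among the points of $D^u$ nearest to $y$. By mass transport, $\pi$ is finite-to-one. Keep an edge $yy'$ if $\pi(y)$ and $\pi(y')$ lie in the same cluster of $\mathcal V^v$. This is an invariant bond percolation with finite clusters. Its expected degree tends to the degree $\Delta$ of $G$ as $v\downarrow u$.

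Now let each vertex spread its degree equally over its finite cluster. Mass transport bounds the expected degree by $\Delta-\inf_S|\partial_ES|/|S|$, where $S$ ranges over finite nonempty sets and $\partial_E S$ is the edge boundary. The infimum is positive by nonamenability, a contradiction.

*Case $N(u)=\infty$.* By Corollary 3.2 there are $r$ and $\delta>0$ such that, with probability $\delta$, the set $C(o)\setminus F_r(o)$ has at least three infinite components.

Fix $M$. Call $x\in\mathcal V^v$ *good* if three components of $C(x)\setminus F_r(x)$ each contain at least $M$ vertices of the $\mathcal V^v$-cluster of $x$. For $v$ close to $u$, $\mathbb P(o\text{ is good})\ge\delta/2$.

In a cluster $S$ of $\mathcal V^v$, take a maximal set of good vertices at mutual distances greater than $2r$. By Lemma 6.2, with $\mu$ the counting measure on $S$, this set has at most $|S|/M$ elements. So the proportion of good vertices in $S$ is at most $|B_{2r}(o)|/M$. Mass transport gives $\delta/2\le|B_{2r}(o)|/M$, which is false for large $M$. ∎

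**Continuity of $\theta$.** The probability that $o$ is connected to distance $n$ in $\mathcal V^u$ is continuous in $u$, and it decreases to $\theta(u)$ as $n\to\infty$. So $\theta$ is upper semicontinuous. Being nonincreasing, it is left-continuous.

Let $u<v<u_*$. By Proposition 4.3, almost surely on $\{o\in D^u\}$ a finite path in $\mathcal V^u$ joins $o$ to $D^v$. By (2.1), $o\in D^t$ for some $t>u$. This gives right-continuity on $[0,u_*)$. If $G$ is nonamenable, $\theta$ vanishes on $[u_*,\infty)$ by (d). ∎

## 7. The non-uniqueness phase

Let $X$ be a simple random walk on $G$ from $o$, independent of $\omega$. Call a set of vertices *thin* if simple random walk almost surely visits it only finitely often, and *thick* otherwise. This does not depend on the starting point. Finite unions of thin sets are thin. So are bounded neighbourhoods of thin sets, by the conditional Borel–Cantelli lemma.

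The following is the analogue of a theorem of Hutchcroft and Pan [7] for insertion-tolerant percolation.

**Proposition 7.1.** If $N(u)=\infty$ almost surely, then almost surely every cluster of $\mathcal V^u$ is thin.

*Proof.* **Step 1: $X$ visits at most two clusters infinitely often.**

We first show that almost surely there are no cluster $C$ and finite set $F$ such that $X$ visits three components of $C\setminus F$ infinitely often. Suppose otherwise. The probability of an invariant event of $(\mathcal V^u,X_{n+\cdot})$ does not depend on $n$. Using this and transience, we find $r$, $L$ and $\delta>0$ such that, with probability $\delta$:

- $X$ visits three components of $C(X_0)\setminus F_r(X_0)$ infinitely often;
- $X$ does not visit $B_{2r}(X_0)$ after time $L$.

Given $M$, choose $L'$ so that, with probability at least $\delta/2$, in addition three such components are each visited at least $M$ times by time $L'$. Call $n$ *good* if this event holds for $X_{n+\cdot}$.

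From the good times in $[0,T)$, select a proportion at least $1/(L+1)$ with gaps greater than $L$. The corresponding sets $F_r(X_n)$ are disjoint. Apply Lemma 6.2 in each cluster, with $\mu$ counting the visits of $X$ during $[0,T+L')$. It shows that there are at most $(L+1)(T+L')/M$ good times in $[0,T)$. Taking expectations and letting $T\to\infty$ gives $\delta/2\le(L+1)/M$. This is false for large $M$.

Now suppose that, for some $x_1,x_2,x_3$, with positive probability their clusters are each visited infinitely often by $X$ and no two of the $x_i$ are connected. The first condition is increasing and the second is decreasing. Apply Proposition 3.1 with $\xi=X$, with $K$ a finite connected set containing the $x_i$, and with $\Omega_0$ the almost sure property just proved. The resulting $\eta'$ violates that property, with $F=\eta'\setminus\eta$. This is a contradiction.

**Step 2: at most two clusters are thick.**

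Let $h_C(x)$ be the probability that a walk from $x$ visits $C$ infinitely often. Each $h_C$ is harmonic, and $\sum_Ch_C\le2$ by Step 1. So $\sum_Ch_C^2$ is bounded and subharmonic, hence harmonic by (H). Then each $h_C^2$ is harmonic, which forces $h_C$ to be constant. By Lévy's 0–1 law the constant is $0$ or $1$. The claim follows.

**Step 3: no cluster is thick.**

Suppose otherwise. By Step 2 there are $x_0,x_1,x_2$ for which the following hold together with positive probability:

- $A^+$: the cluster of $x_0$ is thick, and those of $x_1,x_2$ are infinite;
- $A^-$: the clusters of $x_1,x_2$ are thin, and $x_1$ is not connected to $x_2$.

By Proposition 3.1, with positive probability there are a thick cluster $C$ and a finite set $F$ such that $C\setminus F$ has two thin infinite components. So for some $r$, the vertex $x=o$ has the following property with positive probability: $C(x)$ is thick, and $C(x)\setminus F_r(x)$ has at least two thin infinite components.

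Give the vertices independent uniform marks. Let $D$ be the set of vertices $x$ that have this property and carry the largest mark in $B_{2r}(x)$. Then $\mathbb P(o\in D)>0$, and the sets $F_r(x)$, $x\in D$, are disjoint.

For $x,y\in D$, write $y\prec x$ if $y$ lies in a thin infinite component of $C(x)\setminus F_r(x)$. Two thin sets cannot cover a thick cluster, so Lemma 6.1 applies to these components. We get three facts.

- By Lemma 6.1(a), $\prec$ is a strict partial order. Moreover, if $y\prec z\prec x$, then $y$ and $z$ lie in the same component of $C(x)\setminus F_r(x)$.
- By Lemma 6.1(b), the elements above any given $y$ form a chain.
- Given $y\prec x$, only finitely many $z$ satisfy $y\prec z\prec x$, since $F_r(z)$ must meet a fixed path from $y$ to $x$ in $C(x)$.

So each point of $D$ has at most one immediate successor. By Lemma 4.1, for $x\in D$ each thin infinite component of $C(x)\setminus F_r(x)$ meets $D$, and hence contains an immediate predecessor of $x$. So $x$ has at least two immediate predecessors.

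Let each point of $D$ send unit mass to its immediate successor, if it has one. Mass transport gives $2\,\mathbb P(o\in D)\le\mathbb P(o\in D)$, a contradiction. ∎

**Proof of Theorem 3(a).** If $N(u)=1$, the Harris–FKG inequality for Poisson processes [8, Section 20.3] gives $\mathbb P(o\leftrightarrow x)\ge\theta(u)^2>0$. So 1 implies 2. Under 2, $\mathbb P(o\leftrightarrow X_n)$ is bounded away from zero, so with positive probability $o\leftrightarrow X_n$ for infinitely many $n$. This is 3. Finally, 3 excludes $N(u)=0$ by transience and $N(u)=\infty$ by Proposition 7.1. So it implies 1, by Theorem 1. ∎

Proposition 7.1, (2.2) and (M) together give the following.

**Corollary 7.2.** Suppose $N(s)=\infty$ almost surely. Almost surely, the following holds for every configuration $\omega'$ obtained from $\omega$ by deleting finitely many trajectories. If $R$ is the union of their ranges, then for every $j$, each level-$s$ vacant cluster of $\omega'$ has only finitely many vertices within distance $j$ of $R$.

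**Proof of Theorem 2(b).** It suffices to treat rational $v<u_*$. Levels $u<u_1$ are covered by (a), and the single level $u=u_1$ by Proposition 4.3.

Let $u_1<u<v$, and suppose an infinite cluster $C$ of $\mathcal V^u$ misses $D^v$. Take a finite path in $G$ from $C$ to $D^v$, and delete the trajectories of $\omega^u$ that meet it. In the new configuration, $C$ lies in a level-$u$ cluster $\widehat C$ that contains an infinite level-$v$ cluster.

By Corollary 7.2 at a rational level $s\in(u_1,u)$, the set $\widehat C\cap R$ is finite. So $C$ is a branch of $\widehat C$. The deleted trajectories avoid $C$, so $C$ still contains no infinite connected set that is vacant at level $v$. The new configuration thus violates Lemma 4.2. By Lemma 2.1(b), this has probability zero. ∎

For the last proof we need a standard fact; see [1, Section 7], [10, Section 3] and [9, Chapter 8].

> **(E)** In any invariant percolation on a unimodular transitive graph, almost surely every cluster with at least three ends has no isolated end and is a transient graph.

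**Proof of Theorem 3(b).** By Theorem 1 we may assume $N(u)=\infty$. Let $f(x,\eta)=1$ if $x\in\eta$ and the cluster $C$ of $x$ in $\eta$ satisfies $(C,\eta)\in\mathcal A$. Let $f(x,\eta)=0$ otherwise. Define
$$\varphi_j(x,\eta)=\mathbb E\big[f(x,\mathcal V^u)\,\big|\,\mathcal V^u\cap B_j(x)=\eta\cap B_j(x)\big],$$
with value $0$ if the conditioning event is null. These functions are diagonally invariant. By martingale convergence, $\mathbb E|\varphi_j(o,\mathcal V^u)-f(o,\mathcal V^u)|\to0$.

Let $Z$ be the delayed walk on the vacant set. At each step it proposes a uniform neighbour in $G$, and moves there if both vertices are vacant. Its transition kernel is symmetric. By mass transport, when $Z_0=o$ any diagonally invariant function of $(Z_n,\mathcal V^u)$ forms a stationary sequence. Also, $f$ is constant along $Z$.

By Birkhoff's theorem, the limiting time average of $|\varphi_j-f|$ along $Z$ has expectation $\mathbb E|\varphi_j-f|$. So it tends to $0$ almost surely along a deterministic subsequence $J$ of indices $j$. Thus almost surely, for every $x$ and almost every delayed walk $Z$ from $x$,
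$$f(x,\mathcal V^u)=\lim_{J\ni j\to\infty}\ \lim_{n\to\infty}\frac1n\sum_{k<n}\varphi_j(Z_k,\mathcal V^u).\tag{7.1}$$

Let $C_1,C_2$ be any two distinct infinite clusters, and let $C_3$ be a third. Take a finite connected set meeting all three, and delete the trajectories of $\omega^u$ that meet it. Let $R$ be the union of their ranges and $\mathcal V'$ the new vacant set. By Lemma 2.1(b), both (E) and (7.1) hold for $\mathcal V'$.

The three clusters lie in one cluster $\widehat C$ of $\mathcal V'$. They are components of $\widehat C\setminus R$, and $\widehat C\cap R$ is finite by Corollary 7.2. So $\widehat C$ has at least three ends. By (E) for $\mathcal V'$ it has no isolated end, so its branch $C_1$ has infinitely many ends. By (E) for $\mathcal V^u$, the graph $C_1$ is transient.

Hence there is $x\in C_1$ from which the delayed walk on $\mathcal V^u$ has positive probability of never visiting the finitely many vertices of $C_1$ adjacent to $R$. On this event, the delayed walks on $\mathcal V^u$ and on $\mathcal V'$ coincide when run with the same proposals.

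By Corollary 7.2, for each $j$ we have $\varphi_j(y,\mathcal V^u)=\varphi_j(y,\mathcal V')$ for all but finitely many $y\in C_1$. The walk is transient, so the averages in (7.1) are the same for the two configurations. Therefore $f(x,\mathcal V^u)=f(x,\mathcal V')$. That is,
$$(C_1,\mathcal V^u)\in\mathcal A\iff(\widehat C,\mathcal V')\in\mathcal A.$$
The same argument applies to $C_2$, which proves the theorem. ∎
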